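\documentclass[11pt]{article}
\usepackage{amsfonts,amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{othm}{Theorem}
\renewcommand{\theothm}{\Alph{othm}}

\begin{document}

\title{Perfect codes in the Johnson scheme correct at most one error}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the Johnson scheme $J(n,w)$ has no nontrivial perfect code of radius $e\ge2$.
This settles Delsarte's 1973 conjecture for all radii but one. For radius $1$ we prove the
conjecture when $n\ge 2^{10^7}$, so it has at most finitely many counterexamples. The remaining
finite range is not settled here. Both results rest on the following fact: if a nontrivial
perfect code exists, then the size of a ball is squarefree, and each of its prime factors has a
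power in one fixed interval of length $O(\sqrt{ew})$.
\end{abstract}

\section{Introduction}
We study a basic existence question of coding theory: can the binary words of length $n$ and
weight $w$ be tiled by balls? These words form the Johnson scheme $J(n,w)$, and the centres of a
tiling by balls of radius $e$ form an \emph{$e$-perfect code}. There are three trivial examples:
the whole space, a single word, and two complementary words when $n=2w$ and $w=2e+1$.

Delsarte~\cite{Del} conjectured in 1973 that there are no others. The corresponding problem for
the Hamming scheme over a finite field was solved in the same period by van Lint and
Tiet\"av\"ainen (see~\cite{vL}), but progress in the Johnson scheme has been slow.
Bannai~\cite{Ban} and Hammond~\cite{Ham} treated $n=2w\pm1$ and $n=2w\pm2$. Roos~\cite{Roos}
showed that $n\le (w-1)(2e+1)/e$. Martin~\cite{Mar} and Etzion~\cite{Etz} found Steiner systems
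inside a perfect code, which restrict $n$ and $w$ to certain residue classes. Etzion and
Schwartz~\cite{ES} used the regularity of a perfect code to obtain divisibility conditions, and
excluded the radii $3$, $7$ and $8$. Gordon~\cite{Gor} excluded radius $1$ for $n\le2^{250}$.
Further families of parameters are excluded in~\cite{SE}, and the book~\cite{Book} surveys the
problem. To our knowledge, no earlier result covers all large radii or all large lengths.

Here we exclude every radius $e\ge2$ (Theorem~\ref{th:main}), and radius $1$ for
$n\ge2^{10^7}$ (Theorem~\ref{th:one}).

\subsection*{Techniques}
Part of our argument resembles that of Kolountzakis, Markakis and Mehta~\cite{KMM}, who studied symmetric
boolean functions without low-order Fourier coefficients. They turn the vanishing of these
coefficients into identities with binomial coefficients, and read the identities modulo primes
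through Lucas' theorem and the periodicity of integer-valued polynomials. A size estimate then
turns each congruence into an equality.

The indicator function of a perfect code also has no low-order Fourier components, and we apply
similar steps to it. The primes, however, play the opposite role. In~\cite{KMM} they are picked
from a short interval. Here they are the prime factors of the size $\Phi$ of a ball, and the
argument forces a power of each of them into a short interval (Lemma~\ref{lm:window}).
We then show that the interval cannot contain enough prime powers. Lloyd's theorem shows that at
most $e$ of them are primes, so the others must account for about half of $\log\Phi$. A lower
bound for linear forms in two logarithms limits their exponents, and this makes their total
contribution too small.

Several ingredients are known. The divisibility conditions, the use of primes dividing $e+1$ and
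the case $e=3$ come from~\cite{ES}. For $e=1$, Lemma~\ref{lm:window} and the idea of summing the
reciprocals of the exponents are due to Gordon~\cite{Gor}. Factoring $\Phi$ through the zeros of
the Lloyd polynomial is classical in the Hamming scheme~\cite{vL}. What we add is the extension of
Gordon's lemma to all radii, its combination with that factorization, and the bound on the
exponents.

\section{Preliminaries}
\subsection*{Perfect Codes}
The vertices of $J(n,w)$ are the $w$-subsets of an $n$-set, with distance $d(X,Y)=|X\setminus Y|$.
We put $v=n-w$. Complementation exchanges $w$ and $v$, so we assume $w\le v$. A ball of radius $e$
has size
$$\Phi=\sum_{i=0}^e\binom wi\binom vi .$$
Distinct words of an $e$-perfect code are at distance at least $2e+1$.

\begin{fact}\label{fact}
A nontrivial $e$-perfect code has $w\ge2e+2$.
\end{fact}
\begin{proof}
There are two codewords $c,c'$, so $w\ge 2e+1$. If $w=2e+1$, the codewords are pairwise disjoint.
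As the code is nontrivial, some point lies outside $c\cup c'$. Together with $e$ points of $c$ and
$e$ points of $c'$, it forms a vertex that meets no codeword in $e+1$ points. This vertex is not
covered.
\end{proof}

A \emph{Steiner system} $S(t,k,u)$ is a family of $k$-subsets (blocks) of a $u$-set in which every
$t$-subset lies in exactly one block.

\subsection*{Fourier Analysis on the Johnson Scheme}
The following facts are standard~\cite{Del,BCN}. The real functions on $J(n,w)$ split into an
orthogonal sum $V_0\oplus\dots\oplus V_w$. The space $V_0\oplus\dots\oplus V_t$ is spanned by the
indicator functions of the families $\{X:X\supseteq T\}$ with $|T|\le t$. The operator
$(A_if)(X)=\sum_{d(X,Y)=i}f(Y)$ acts on $V_j$ as a scalar $E_i(j)$, where
\begin{equation}\label{gen}
\sum_iE_i(j)z^i=(1-z)^j\sum_k\binom{w-j}k\binom{v-j}kz^k .
\end{equation}
The numbers
$$\theta_j=E_1(j)=(w-j)(v-j)-j=wv-j(n+1-j)$$
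are distinct, and
$$\theta_jE_i(j)=(i+1)^2E_{i+1}(j)+i(n-2i)E_i(j)+(w-i+1)(v-i+1)E_{i-1}(j).$$
Thus, for $e\le w$, $E_e(j)$ is a polynomial in $\theta_j$ of degree $e$ with leading coefficient
$1/e!^2$. Its zeros are the eigenvalues of the symmetric tridiagonal $e\times e$ matrix with entries
\begin{equation}\label{jacobi}
M_{i,i}=i(n-2i)\quad(0\le i<e),\qquad M_{i-1,i}=i\sqrt{(w-i+1)(v-i+1)}\quad(1\le i<e).
\end{equation}

\subsection*{Binomial Coefficients Modulo a Prime}
Let $p$ be a prime. Lucas' theorem states that $\binom Rk\equiv\prod_i\binom{R_i}{k_i}\pmod p$, where
$R_i$ and $k_i$ are the digits in base $p$. If $q$ is a power of $p$ and $k<q$, then the
integer-valued polynomial $\binom Xk$ has period $q$ modulo $p$, because $(1+z)^q\equiv1+z^q$.
Kummer's theorem states that the exponent of $p$ in $\binom{v+k}k$ is the number of carries when
$v$ and $k$ are added in base $p$.

\section{Main Section}
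Throughout, $\mathcal C$ is a nontrivial $e$-perfect code in $J(n,w)$. The letter $e$ always denotes
the radius, logarithms are natural, and $p,\ell$ denote primes.

\subsection{An Arithmetic Formulation}
We first collect what the local structure of $\mathcal C$ says about the parameters. The arguments
are those of~\cite{Roos,Mar,Etz}.

\begin{lemma}\label{lm:param}
\begin{enumerate}
\item[(a)] $w\equiv v\equiv e\pmod{e+1}$ and $w\ge e^2+4e+2$.
\item[(b)] $ev\le(e+1)w-(2e+1)$.
\item[(c)] If $e=2$, then $w\equiv v\equiv2\pmod{12}$ and $w\ge26$. If $e=3$, then
$w\equiv3\pmod{20}$. If $e\ge4$, then $2w\ge3e^2+11e+6$.
\end{enumerate}
\end{lemma}
\begin{proof}
Fix a codeword $c$ and a set $B$ of $e+1$ points outside $c$. Let $A\subseteq c$ have size $e+1$.
A codeword $c'$ is within distance $e$ of $(c\setminus A)\cup B$ exactly when $d(c,c')=2e+1$,
$A\subseteq c\setminus c'$ and $B\subseteq c'$. So the sets $c\setminus c'$ arising in this way form an
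$S(e+1,2e+1,w)$. By complementation there is also an $S(e+1,2e+1,v)$. Let $u\in\{w,v\}$. Counting
the blocks through $e+1-k$ points gives
\begin{equation}\label{steiner}
\frac{(u-e)(u-e+1)\cdots(u-e+k-1)}{(e+1)(e+2)\cdots(e+k)}\in\mathbb Z\qquad(1\le k\le e+1).
\end{equation}
For $k=1$ and $k=2$ this says that $u=e+(e+1)t$ with $t(t-1)\equiv0\pmod{e+2}$.

The blocks through $e-1$ fixed points give an $S(2,e+2,u-e+1)$ in which each point lies on $t$
blocks. It has more than one block by Fact~\ref{fact}. A point outside a block is joined to the
points of that block by $e+2$ different blocks, so $t\ge e+2$. This proves (a).

Next let $Y$ have $w+2$ points, and call a vertex $Z$ \emph{close} to $Y$ if $|Z\cap Y|>w-e$. Two close
vertices are at distance at most $2e$, so at most one codeword is close to $Y$. Comparing with a
ball centred at a $w$-subset of $Y$, we see that the number of close vertices is $\Phi-\Delta$, where
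$$\Delta=\binom we\binom{v-2}e-\binom w{e+1}\binom{v-2}{e-1}.$$
The sign of $\Delta$ is that of $(e+1)v-ew-(2e+1)$. Since $\mathcal C$ has density $1/\Phi$, a random $Y$
has a close codeword with probability $1-\Delta/\Phi$. Hence $\Delta\ge0$.

If $\Delta>0$, some $Y$ has no close codeword. Every $w$-subset of $Y$ is then covered by a unique
codeword $c$, and this codeword has $|c\cap Y|=w-e$. The sets $Y\setminus c$ therefore form an
$S(2,e+2,w+2)$. In our case $\Delta>0$, because $v\ge w$ and $v>2e+1$. Exchanging $w$ and $v$ gives (b),
and gives an $S(2,e+2,v+2)$ when (b) is strict.

If an $S(2,e+2,u+2)$ exists, counting its blocks gives $t(t+1)\equiv0\pmod{e+2}$. Hence
$e+2\mid 2t$, and for $e=2,3$ the two congruences force $e+2\mid t$. This gives the residues of $w$ in (c).
For $e=2$ the number $w$ is even, so (b) is strict and $v\equiv2\pmod{12}$ as well.

Finally, take $u=w$ and suppose that $e\ge2$ and $t=e+2$. Then $w-e\equiv2\pmod{e+3}$, and
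\eqref{steiner} with $k=3$ gives $e+3\mid12$. So $e$ is $3$ or $9$. For $e=9$, condition \eqref{steiner} with
$k=4$ fails, since $13\nmid110\cdot111\cdot112\cdot113$. Thus $2t\ge3(e+2)$ for $e=2$ and for $e\ge4$, which
gives the lower bounds in (c).
\end{proof}

We now pass to the Fourier expansion of the code. The first assertion below is Lloyd's
theorem~\cite{Del,Biggs}. Put $\Psi(j)=E_0(j)+\dots+E_e(j)$.

\begin{lemma}\label{lm:lloyd}
The function $\Psi$ vanishes at $e$ integers $1\le j_1<\dots<j_e\le w$, and
\begin{equation}\label{factor}
e!^2\,\Phi=\prod_{i=1}^ej_i\,(n+1-j_i).
\end{equation}
Moreover, with $s=w+1-j_1$,
\begin{equation}\label{design}
\Phi\ \Big|\ \binom{v+k}k\qquad\text{for all }s\le k\le w .
\end{equation}
\end{lemma}
\begin{proof}
Let $\chi=\sum_j\chi_j$, with $\chi_j\in V_j$, be the indicator function of $\mathcal C$. From
$(A_0+\dots+A_e)\chi=1$ we get $\chi_0=1/\Phi$ and $\Psi(j)\chi_j=0$ for $j\ge1$. The functions
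$A_0\chi,\dots,A_e\chi$ are indicators of disjoint nonempty sets, and they lie in the span of the $\chi_j$.
So at least $e$ of the $\chi_j$ with $j\ge1$ are nonzero. As $\Psi(j)$ is a polynomial of degree $e$ in
$\theta_j$, we conclude that $\Psi(j)=e!^{-2}\prod_i(\theta_j-\theta_{j_i})$. Setting $j=0$ gives
\eqref{factor}.

The components $\chi_1,\dots,\chi_{w-s}$ vanish. Hence for $s\le k\le w$ a set of $w-k$ points lies in
exactly $\binom{v+k}k/\Phi$ codewords. This number is an integer.
\end{proof}

To use \eqref{design} we need $s$ to be small. Let $\kappa=\max(4e-6,\,3e-2)$, so that $\kappa<4e$.

\begin{lemma}\label{lm:s}
We have $(s-1)^2<\kappa v$, $\ s\le(w+1)/2$, and $v+s<2w$.
\end{lemma}
\begin{proof}
Put $x=s-1=w-j_1$ and $a=v-w$. Dividing \eqref{gen} by $1-z$ shows that $\Psi(j)$ equals the
eigenvalue $E_e(j-1)$ of the scheme $J(n-2,w-1)$. In that scheme the value of $\theta_{j_1-1}$ is
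$$\theta'=x(x+a+1)-(w-1).$$
So $\theta'$ is an eigenvalue of the matrix \eqref{jacobi} for $J(n-2,w-1)$. That matrix is nonnegative,
with $M_{i,i}\le i(n-2)$ and $M_{i-1,i}\le i(n-2)/2$. Its last row sum is at most $\frac32(e-1)(n-2)$, and
the others are at most $(2e-\frac72)(n-2)$. Hence $\theta'\le(\kappa-1)(n-2)/2$, that is,
$$x(x+1)+a\Big(x-\frac{\kappa-1}2\Big)\le\kappa(w-1).$$
If $x\ge(\kappa-1)/2$, it follows that
\begin{equation}\label{sbound}
s(s-1)\le\kappa(w-1).
\end{equation}
Otherwise $s(s-1)<\kappa^2/4$, and \eqref{sbound} again holds. This proves the first claim.

If $s\ge(w+2)/2$, then $s(s-1)>(w+3)(w-1)/4$, so $w<4\kappa-3$. By Lemma~\ref{lm:param} this
leaves only $e=3$, $w=23$. In that case \eqref{sbound} gives $s\le12$. So $s\le(w+1)/2$ always.

For $e\ge2$, Lemma~\ref{lm:param}(b) gives $v\le3w/2-2$, and the last claim follows. For $e=1$ we
have $\theta'=0$, so $x(x+a+1)=w-1$. Then $x\ge1$ and $v+s=w+(x+a+1)<2w$.
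\end{proof}

\subsection{No codes of radius $e\ge2$.}

\begin{theorem}\label{th:main}
For $e\ge2$ there is no nontrivial $e$-perfect code in any Johnson scheme.
\end{theorem}

We prove four lemmas, valid for all $e\ge1$, and then treat $e=3$, $e=2$ and $e\ge4$ in turn.
The first lemma reads \eqref{design} modulo a prime.

\begin{lemma}\label{lm:window}
The number $\Phi$ is squarefree, and every prime $p\mid\Phi$ has a power $q_p=p^{\alpha_p}$ in the interval
$I=(v,v+s]$.
\end{lemma}
\begin{proof}
Let $q$ be the least power of $p$ exceeding $w$. Choose $0\le R<q$ with $R\equiv-v-1\pmod q$. By
periodicity, for $k\le w$,
$$\binom{v+k}k=(-1)^k\binom{-v-1}k\equiv(-1)^k\binom Rk\pmod p .$$
So by \eqref{design} and Lucas' theorem, no $k\in[s,w]$ has all its digits at most those of $R$.
In particular $R\notin[s,w]$.

Suppose that $R>w$. Start from $k=R$, and while $k>w$ lower the last nonzero digit of $k$ by one.
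A number strictly between $w$ and $q$ is not a power of $p$, so each step leaves at least $k/2$. We
stop at some $k$ with $(w+1)/2\le k\le w$. This $k$ lies in $[s,w]$, which is a contradiction.

Hence $R<s$. The positive integer $v+R+1$ is divisible by $q$, and it is at most $v+s<2w<2q$. It
therefore equals $q$, and $q\in I$.

Now let $k$ be the largest multiple of $q/p$ not exceeding $w$. Then $(w+1)/2\le k\le w$. Both $v$ and $k$
are less than $q$, and only the digit of $k$ in place $q/p$ is nonzero. So there is at most one carry
in $v+k$. By Kummer's theorem and \eqref{design}, $p^2\nmid\Phi$.
\end{proof}

\noindent{\bf Notation.} We write $K$ for the product of the primes $p\mid\Phi$ with $\alpha_p\ge2$.
Note that $q_p<2w$ for every $p\mid\Phi$.

\begin{lemma}\label{lm:K}
$K>(w/2)^e/e!^2$.
\end{lemma}
\begin{proof}
Let $p\mid\Phi$ have $\alpha_p=1$, so that $p>v$. In \eqref{factor} we have $j_i\le w<p$ and
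$n+1-j_i\le v+s<2p$. Hence $p$ is one of the numbers $n+1-j_i$. As $\Phi$ is squarefree,
\eqref{factor} gives $K\ge j_1\cdots j_e/e!^2$. Finally $j_i\ge w+1-s>w/2$.
\end{proof}

\begin{lemma}\label{lm:small}
Every prime $p$ dividing $e+1$ divides $\Phi$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lm:param}(a), the last digit of both $w$ and $v$ in base $p$ is $p-1$. Also
$\binom{p-1}i\equiv\pm1\pmod p$ for $0\le i<p$. Split the $e+1$ terms of $\Phi$ into runs of $p$ consecutive
terms. By Lucas' theorem the terms in each run are congruent modulo $p$.
\end{proof}

So $I$ contains a power of a small prime. No other prime power in $I$ can then have a very large
exponent. To show this we use the rational case of~\cite[Corollary~2, with $m=10$]{Lau}.

\begin{othm}[Laurent]\label{th:laurent}
Let $a_1,a_2>1$ be multiplicatively independent integers and let $b_1,b_2$ be positive integers. Put
$h_i=\max(1,\log a_i)$ and $b'=b_1/h_2+b_2/h_1$. Then
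$$\log|b_2\log a_2-b_1\log a_1|\ge-25.2\,\max(\log b'+0.38,\,10)^2\,h_1h_2 .$$
\end{othm}

\begin{lemma}\label{lm:exp}
Let $p_0$ and $p$ be distinct prime factors of $\Phi$, with $p$ odd. Then
$\alpha_p<14000\max(1,\log p_0)$.
\end{lemma}
\begin{proof}
Write $\alpha=\alpha_p$, $h=\max(1,\log p_0)$ and $\mu=\alpha/h$, and suppose that $\mu\ge14000$.
Let $\Lambda=\log q_p-\log q_{p_0}$. Since $v>e^2$, Lemma~\ref{lm:s} gives
$$|\Lambda|<(s-1)/v<2\sqrt{e/v}<2v^{-1/4}.$$
As $v>p^\alpha/2$, we get $-\log|\Lambda|>(\alpha/4-1)\log p$.

Apply Theorem~\ref{th:laurent} with $a_1=p_0$ and $a_2=p$. From $q_{p_0}<2q_p$ we obtain
$$b'<\frac{\alpha+1}{\log p_0}+\frac\alpha h\le\frac{2.45\alpha+1.45}h<3\mu .$$
Therefore $\mu/4-1<25.2\,(\log 3\mu+0.38)^2$. At $\mu=14000$ the two sides are $3499$ and less than
$3070$, and from there on the left side grows faster. This is a contradiction.
\end{proof}

\noindent{\bf The case $e=3$.}
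Here $w\equiv v\equiv3\pmod4$. For $u\equiv 3\pmod 4$ the number $\binom u2$ is odd and
$\binom u3\equiv-\binom u2\pmod4$. Hence
$$\Phi\equiv1+wv+2\binom w2\binom v2\equiv0\pmod4,$$
contrary to Lemma~\ref{lm:window}.

\medskip
\noindent{\bf The case $e=2$.}
Lemma~\ref{lm:small} gives $3\mid\Phi$. Since $w\equiv v\equiv2\pmod4$, the number
$\Phi=1+wv+\binom w2\binom v2$ is also even. So $I$ contains numbers $2^m$ and $3^\beta$, with
$\beta<14000$ by Lemma~\ref{lm:exp}. As $\kappa=4$,
\begin{equation}\label{23}
|2^m-3^\beta|\le s-1<2\sqrt v .
\end{equation}
Put $\xi=\log3/\log2$. Using $v>3^\beta/2$, we get $|m-\beta\xi|<4.1\cdot3^{-\beta/2}$.

The convergents of $\xi$ have denominators $1,2,5,12,41,53,306,665,15601,\dots$. By their best
approximation property,
$$|m-\beta\xi|\ge|1054-665\xi|>6\cdot10^{-5},$$
so $\beta\le20$. Then $|m-\beta\xi|\ge|19-12\xi|>0.019$, so $\beta\le9$. Since
$26\le v<\min(2^m,3^\beta)$, the only pairs left that satisfy \eqref{23} are $\{27,32\}$ and $\{243,256\}$.

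In the first case $I\subseteq(26,37]$, and in the second $I\subseteq(223,274]$. Neither interval contains
another prime power with exponent at least $2$. Thus $K=6$, whereas Lemma~\ref{lm:K} gives
$K>26^2/16$.

\medskip
\noindent{\bf The case $e\ge4$.}
Let $H(y)=\sum_{\ell\le y}1/\ell$. We need the following estimates from~\cite{RS}.

\begin{othm}[Rosser--Schoenfeld]\label{th:rs}
There is a constant $c_0=0.2614\ldots$ such that, for $y>1$,
$$-\frac1{2\log^2y}<H(y)-\log\log y-c_0<\frac1{\log^2y}.$$
Also, the least common multiple of the positive integers up to $y$ is less than $\exp(1.03883\,y)$.
\end{othm}

Let $n_\ell$ be the number of odd primes $p\mid K$ such that $\ell$ is the least prime factor of $\alpha_p$.
Each such $p$ is less than $(2w)^{1/\ell}$, and $q_p$ is an odd $\ell$-th power. Two odd $\ell$-th powers in $I$
differ by more than $2\ell v^{1-1/\ell}$. So Lemma~\ref{lm:s} gives
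\begin{equation}\label{count}
n_\ell-1<\frac{\sqrt\kappa}{2\ell}\,v^{1/\ell-1/2}.
\end{equation}
This holds for every $e\ge1$. In the present case $\kappa=4e-6$ and $v>e^2$, so
$$n_2-1<\tfrac14\sqrt{4e-6},\qquad n_3-1<\tfrac13e^{1/6},\qquad n_\ell\le1\quad(\ell\ge5).$$
Let $\delta=\frac12\max(n_2-1,0)+\frac13\max(n_3-1,0)$. Then
\begin{equation}\label{delta}
\delta=0\ \ (e\le5),\qquad\delta\le\tfrac12\ \ (e\le17),\qquad\delta\le\tfrac32\ \ (e\le44),\qquad
\delta\le\tfrac13\sqrt e\ \ (\text{all }e\ge4).
\end{equation}

Put $L=\log 2w$ and $B(e)=\log(2\cdot4^e\,e!^2)$. If every odd prime $p\mid K$ has $\alpha_p\le y$, then
$K\le2(2w)^{\delta+H(y)}$. Lemma~\ref{lm:K} then gives
\begin{equation}\label{ineqA}
(e-\delta-H(y))\,L<B(e).
\end{equation}
In general, fix a prime $p_0\mid e+1$. By Lemmas~\ref{lm:small} and~\ref{lm:exp}, every odd prime
$p\mid K$ other than $p_0$ has $\alpha_p<y_0=14000\log(e+1)$. The prime $p_0$ contributes a factor of at most
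$e+1$ to $K$. So we always have
\begin{equation}\label{ineqB}
(e-\delta-H(y_0))\,L<B(e)+\log(e+1).
\end{equation}
By Theorem~\ref{th:rs}, $H(y_0)<2.54+0.11\log\log(e+1)$. We reach a contradiction in each of three
ranges.

\smallskip
(i) \emph{$e\ge45$.} Here $\delta+H(y_0)<\frac34\sqrt e$. Lemma~\ref{lm:param}(c) gives
$L\ge\log(3(e+1)^2)$. The inequality of the means gives $4^e\,e!^2\le(e+1)^{2e}$. So \eqref{ineqB}
implies
$$e\log3<\log(2e+2)+\tfrac34\sqrt e\,\log(3(e+1)^2).$$
At $e=45$ the left side exceeds $49$ and the right side is below $49$. After division by $e$ the right
side is decreasing, so the inequality fails for all $e\ge45$.

\smallskip
(ii) \emph{$4\le e\le44$ and $2w>3^{11}$.} Here $L>12$, $H(y_0)<2.7$ and $\delta\le(e-4)/4$. The left
side of \eqref{ineqB} thus exceeds $9e-20.4$, which is $15.6$ at $e=4$. The right side is below $14.3$ at
$e=4$. From $e$ to $e+1$ it increases by $\log(4(e+1)(e+2))$, which is less than $9$ for $e\le43$. So
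\eqref{ineqB} fails.

\smallskip
(iii) \emph{$4\le e\le44$ and $2w\le3^{11}$.} Every odd prime $p\mid K$ now has $\alpha_p\le10$, and
$H(10)<1.18$. Put
$$g_T(e)=(e-T)\log(3e^2+11e+6)-B(e).$$
By Lemma~\ref{lm:param}(c), \eqref{delta} and \eqref{ineqA}, we have $g_T(e)<0$, where $T=1.18$ for
$4\le e\le5$, $\ T=1.68$ for $6\le e\le17$, and $T=2.68$ for $18\le e\le44$. But
$$g_{1.18}(4)>0.3,\qquad g_{1.68}(6)>0.2,\qquad g_{2.68}(18)>9 .$$
When $e$ increases by $1$, the quantity $3e^2+11e+6$ grows by a factor of at least $1+1/e$, and its new
value exceeds $3(e+1)^2$. Hence, in each of the three ranges,
$$g_T(e+1)-g_T(e)>\log\tfrac34+\frac{e-T}{e+1}>0 .$$
So $g_T(e)>0$ throughout, a contradiction. Theorem~\ref{th:main} is proved. \qed

\subsection{A bound on the length for $e=1$.}

For radius $1$ the count of prime powers gives no contradiction by itself. We use in addition
the exact factorization of $j_1$.

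\begin{theorem}\label{th:one}
If $J(n,w)$ has a nontrivial $1$-perfect code, then $n<2^{10^7}$.
\end{theorem}
\begin{proof}
Since $n<3w$, we may assume $w>2^{30}$. Put $j=j_1$, $x=w-j=s-1$ and $y=v-j$. The equation
$\Psi(j)=1+\theta_j=0$ reads
$$j=1+xy,\qquad 1\le x\le y .$$
By \eqref{factor}, $j$ divides $\Phi$. Hence $j=2^\varepsilon\prod_{p\in\mathcal P}p$, where $\varepsilon\in\{0,1\}$
and $\mathcal P$ is a nonempty set of odd primes. Each $p\in\mathcal P$ has $\alpha_p\ge2$, because $p\le w<q_p$.
By Lemma~\ref{lm:small}, $\Phi$ is even, and we write $q_2=2^m$. Lemma~\ref{lm:exp} gives $\alpha_p<14000$
for $p\in\mathcal P$. By Theorem~\ref{th:rs}, the least common multiple $D$ of these exponents satisfies
$\log D<14544$. Put
$$\sigma=\sum_{p\in\mathcal P}\frac1{\alpha_p}.$$
From $w/2<j<q_p<2w$ and $\log p=(\log q_p)/\alpha_p$ we get
\begin{equation}\label{sigma}
0.9<\frac{\log(w/4)}{\log 2w}<\sigma<1 .
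\end{equation}

We first bound $x$. The number $\gamma=m(1-\sigma)-\varepsilon$ is an integer multiple of $1/D$. The
factorization of $j$ gives
$$\gamma\log2=(1-\sigma)\log\frac{q_2}j+\sum_{p\in\mathcal P}\frac1{\alpha_p}\log\frac{q_p}j .$$
The right side is a convex combination of numbers $\log(q/j)$ with $q\in I$. Each of them is positive
and at most
$$\log\frac{v+s}j<\frac{x+y+1}{xy}\le\frac3x .$$
Hence $1/D\le\gamma<3/(x\log2)$, and $x<4.33D$.

Next we bound the primes. Let $p\in\mathcal P$ and write $q_p=v+r$ with $1\le r\le x+1$. Then $p$ divides
$q_p-j=y+r$, so it divides $x(y+r)-j=xr-1$. If $xr=1$, then $q_p=2j$, which is impossible for odd
$p$. Therefore $p<x(x+1)<25D^2$, and $\log p<29100$.

Finally we find a small exponent. Since $\kappa=1$, inequality \eqref{count} gives $n_\ell\le1$ for all
$\ell$. There are $46$ primes below $200$. If every $p\in\mathcal P$ had $\alpha_p\ge200$, then
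Theorem~\ref{th:rs} would give
$$\sigma\le\frac{46}{200}+H(14000)-H(200)<0.23+0.62,$$
contrary to \eqref{sigma}. So some $p\in\mathcal P$ has $\alpha_p<200$. Then
$\log v<\log q_p<200\cdot29100$, and $n\le2v<2^{10^7}$.
\end{proof}

Together, the two theorems give:
\begin{corollary}
Delsarte's conjecture has at most finitely many counterexamples. Any counterexample has radius $1$
and length less than $2^{10^7}$.
\end{corollary}

\section{Discussion}
We fall short of the full conjecture in one respect. Given Gordon's result~\cite{Gor}, what remains is
radius $1$ with $2^{250}<n<2^{10^7}$.

The proof reduces this range to a computation that does not involve codes. By \eqref{sigma} and
$n_2\le1$, some $p\in\mathcal P$ has $3\le\alpha_p<14000$, and $|q_p-2^m|<\sqrt v<2^{m/2}$. It would
therefore suffice to verify that no $2^m$ with $250\le m<10^7$ lies within $2^{m/2}$ of the $\beta$-th power
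of an odd prime, for $3\le\beta<14000$. We have not carried out this computation.

\end{document}
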